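# Non-expanding sets in polynomial Cayley graphs: a proof of the Gowers–Janzer conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Khot, Minzer and Safra described the non-expanding sets in the Cayley graph generated by rank-one matrices. Gowers and Janzer conjectured a description for tensors of every order. We prove their conjecture, with a logarithmic number of constraints and quasipolynomial density. We deduce it from a theorem about every Cayley graph on $\mathbb F_p^N$ generated by the values of a bounded-degree polynomial map: a set that retains a random step with probability $\eta$ is dense in an affine subspace that retains it with probability $(1-\varepsilon)\eta$. The proof is short and needs no information about the spectrum of the graph. We also obtain global hypercontractivity for tensors of every order.

## 1. Introduction

Let $p$ be prime, let $G$ be a finite vector space over $\mathbb F_p$, and let $\mu$ be a probability measure on $G$. A nonempty set $A\subseteq G$ is **$\eta$-closed** if
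$$\Pr_{x\in A,\ b\sim\mu}[x+b\in A]\ge\eta .$$
A coset of a subspace $H$ is $\mu(H)$-closed. We ask when such cosets account for all closed sets.

The main example is the **tensor graph**. Here $G=V_1\otimes\dots\otimes V_d$, and $\mu$ is the law of $v_1\otimes\dots\otimes v_d$ for independent uniform $v_i\in V_i$. Write $V_I=\bigotimes_{i\in I}V_i$. A **$k$-simple set** is a coset of a subspace
$$\bigcap_{\emptyset\ne I\subseteq[d]}H_I\otimes V_{[d]\setminus I},\qquad H_I\le V_I,\quad \operatorname{codim}H_I\le k .$$

Gowers and Janzer [GJ, Conjecture 1.4] conjectured that, for $p=2$, every $\eta$-closed set has density at least $\rho(d,\eta)>0$ in a $k(d,\eta)$-simple set. They take the $v_i$ to be nonzero. A set that is $\eta$-closed in their sense is also $\eta$-closed in ours.

### Previous results

- **Matrices.** The case $d=2$ is the theorem of Khot, Minzer and Safra [KMS], in the form given by Barak, Kothari and Steurer [BKS]. It completed the proof of the 2-to-2 conjecture, and it is an ingredient of the recently announced proof of the Unique Games Conjecture [O].
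- **Bounds for matrices.** Ellis, Kindler and Lifshitz [EKL] obtained $k=O(r)$ and $\rho=p^{-O(r^2)}$ for $\eta=p^{-r}$. They did so by proving a matrix analogue of the global hypercontractivity of [KLLM]. Evra, Kindler and Lifshitz [EvKL] extended this to higher norms and level inequalities.
- **Higher order.** The problem for $d\ge3$ was raised in [BKS]. Gowers and Janzer proved their conjecture for sets that are almost invariant under a fixed dense set of generators, and in particular for subspaces. Bounds for subspaces follow from the comparison of partition rank and analytic rank. That comparison is polynomial by Janzer [J] and Milićević [M], and linear by Chen and Ye [CY].

To my knowledge, the conjecture was open for every $d\ge3$.

### New results

**Theorem A.** There is an absolute constant $C$ with the following property. Let $\Phi:\mathbb F_p^n\to G$ be a polynomial map of degree at most $d$, where $d\ge1$. Let $\mu$ be the law of $\Phi(z)$ for uniform $z$, and let $0<\eta,\varepsilon\le1$. Then every $\eta$-closed set has density at least
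$$\exp\Big(-\big(pd\,\varepsilon^{-1}\log(e/\eta)\big)^{Cd}\Big)$$
in a coset of some subspace $H$ with $\mu(H)\ge(1-\varepsilon)\eta$.

No symmetry of $\Phi$ is assumed, and $p$ may be smaller than $d$. Besides tensors, the theorem covers the generators $v^{\otimes d}$ and $v_1\wedge\dots\wedge v_d$. It also covers products of $d$ affine forms, as in the Reed–Muller short code [BGH+].

**Theorem B (the Gowers–Janzer conjecture).** Every $\eta$-closed set in the tensor graph of order $d$ has density at least $\rho$ in some $k$-simple set, where
$$k=O_d\big(\log_p(2/\eta)\big),\qquad \rho=\exp\Big(-\big(pd\log(e/\eta)\big)^{O(d)}\Big).$$

For $d\ge2$, the order of $k$ is optimal (Section 7). For $d=2$ we obtain a new proof of the Khot–Minzer–Safra theorem, although our density bound is weaker than that of [EKL].

For the next result, identify characters of the tensor space with $d$-linear forms, where $d\ge2$. The *partition rank* of a form is the least number of products $\alpha(v_I)\beta(v_{[d]\setminus I})$ of multilinear forms, with $\emptyset\ne I\subsetneq[d]$, that sum to it. The *degree* of $g:G\to\mathbb C$ is the largest partition rank in its Fourier support. A **$k$-restriction** is a $k$-simple set with $H_{[d]}=G$.

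**Theorem C (global hypercontractivity for tensors).** For every $p$, $d\ge2$ and $2<q<\infty$ there is $C$ with the following property. Let $r\ge1$ be an integer. If $g$ has degree at most $r$, and $\mathbb E_{x\in\mathcal R}|g(x)|^2\le\sigma^2$ for every $Cr$-restriction $\mathcal R$, then
$$\mathbb E|g|^q\le \exp(Cr^C)\,\sigma^{q-2}\,\mathbb E|g|^2 .$$

We use only one property of polynomial maps. An **$(m,D)$-sampler** for $\mu$ is a tuple of pairwise independent random vectors $b_1,\dots,b_m$, each with law $\mu$, whose span always has dimension at most $D$. Here $D$ is a positive integer.

**Theorem D.** There is an absolute constant $C_0$ with the following property. Let $0<\eta\le1$, and let $Q\ge C_0\,pD\log(e/\eta)$ be an integer. Suppose that $\mu$ has an $(m,D)$-sampler with $m\ge Q^{400}\eta^{-2}$. Then every $\eta$-closed set has density at least $\exp(-Q^{402})$ in a coset of some subspace $H$ with $\mu(H)\ge(1-1/Q)\eta$.

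Independent samples give an $(m,m)$-sampler for every $\mu$, and the examples in [GJ] rule out such a structure theorem for arbitrary $\mu$. Theorem D shows that a fixed power saving over the trivial sampler suffices. We have not optimized the exponents.

In Section 7 we also prove, for the tensor graph, the "highly asymmetric Balog–Szemerédi–Gowers" statement that [GJ] left open.

The proofs of Theorems A and D are self-contained. Theorems B and C also use known comparisons of tensor ranks, stated in Section 7.

### Outline

We smooth $1_A$ to obtain a positive approximate eigenfunction $F$, and study the ratios $\theta_x(b)=F(x+b)/F(x)$.

1. Since $G$ is abelian, $\theta_x$ changes little along a typical edge.
2. In a space of small dimension, this forces $\theta_x$ to be close to the indicator of a subspace. Hence, in general, $\theta_x$ is close to the indicator of a set $B_x$ that looks like a subspace on most samples.
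3. Sets of this kind cannot drift far in small steps, however many steps are taken. So $B_x$ is almost constant on almost invariant pieces of $F$.
4. Such a piece is almost invariant under a fixed set of generators, and hence under a subspace.

Step 1 uses Doob's $h$-transform and is a discrete relative of the Choquet–Deny and Li–Yau arguments. The Fourier calculation in step 4 is like the one in [GJ].

## 2. Notation and a functional statement

Norms and inner products on $G$ use counting measure, and $\|\cdot\|$ is the $\ell^2$ norm. We write
$$|h|_\mu=\sum_b\mu(b)|h(b)|,\qquad Tf(x)=\sum_b\mu(b)f(x+b),\qquad E_Hf(x)=\mathbb E_{h\in H}f(x+h).$$
The notation $X\ll Y$ means $X\le CY$ for an absolute constant $C$. We take $C_0$, and hence $Q$, to be sufficiently large.

Replacing $\mu(b)$ by $(\mu(b)+\mu(-b))/2$ changes neither closedness nor the measures of subspaces. So we assume that $\mu$ is symmetric, which makes $T$ self-adjoint.

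For an outcome $\omega=(b_1,\dots,b_m)$ of the sampler, let $\Gamma_\omega$ be its span. Let $\mu_\omega$ be the uniform measure on the multiset $\{\pm b_1,\dots,\pm b_m\}$. Pairwise independence gives, for every real function $h$,
$$\mathbb E_\omega\,\mu_\omega(h)=\mu(h),\qquad \operatorname{Var}_\omega\mu_\omega(h)\le\mu(h^2)/m. \tag{1}$$

**Theorem 2.1.** Assume the hypotheses on $\mu,Q,m$ of Theorem D, with $\mu$ symmetrized as above. If $f\ge0$ and $\|Tf\|\ge\eta\|f\|>0$, then there is a subspace $H$ such that

- (a) $\mu(H)\ge(1-1/Q)\eta$;
- (b) $\max E_Hf\ge\exp(-Q^{402})\,\|f\|^2/\|f\|_1$;
- (c) $\mu(H\setminus H')\ge Q^{-2}\eta$ for every hyperplane $H'$ of $H$.

Throughout, hyperplanes are linear. If $A$ is $\eta$-closed, then $\|1_A\|\,\|T1_A\|\ge\langle 1_A,T1_A\rangle\ge\eta\|1_A\|^2$. So Theorem 2.1 implies Theorem D.

## 3. Positive approximate eigenfunctions

In this section $\mu$ is any symmetric probability measure on $G$.

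**Lemma 3.1.** Let $f\ge0$ satisfy $\|Tf\|\ge\eta\|f\|>0$. Let $0<\delta\le1/4$ and $M=\lceil4\delta^{-2}\log(e/\eta)\rceil$. There are $\lambda\in[\eta,1]$ and a convex combination $g$ of translates of $f$ such that
$$\|Tg-\lambda g\|<\delta\lambda\|g\|,\qquad \|g\|\ge\tfrac12\eta^M\|f\|.$$

*Proof.* Put $a_j=\|T^jf\|$ and $\lambda_j=a_{j+1}/a_j$. Since $a_{j+1}^2=\langle T^jf,T^{j+2}f\rangle\le a_ja_{j+2}$, the $\lambda_j$ are nondecreasing and lie in $[\eta,1]$. Hence, for some $j<M$,
$$(\lambda_{j+1}/\lambda_j)^2\le\eta^{-2/M}\le e^{\delta^2/2}<1+\delta^2.$$
Set $\lambda=\lambda_j$ and $g=(\lambda T^jf+T^{j+1}f)/(1+\lambda)$. Then
$$(1+\lambda)^2\|Tg-\lambda g\|^2=\|T^{j+2}f-\lambda^2T^jf\|^2=(\lambda_{j+1}^2-\lambda^2)a_{j+1}^2<\delta^2\lambda^2a_{j+1}^2 .$$
By nonnegativity, $(1+\lambda)\|g\|\ge a_{j+1}\ge\eta^M\|f\|$. Both claims follow. ∎

For $0<\lambda\le1$ and $0<\delta\le1/4$, a **$(\lambda,\delta)$-eigenfunction** is a strictly positive function $F$ with
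$$\|F\|=1,\qquad \|TF-\lambda F\|\le\delta\lambda .$$
Given such an $F$, let $\mathbb E_F$ denote expectation over $x$ with law $F^2$. Define
$$\theta_x(b)=\frac{F(x+b)}{F(x)},\qquad \kappa(x)=\Big|\frac{TF(x)}{\lambda F(x)}-1\Big|,\qquad \Delta(x,y)=\min\big(1,\lambda^{-1}|\theta_x-\theta_y|_\mu\big).$$
Then $\Delta$ is a pseudometric, and $\mathbb E_F\kappa^2\le\delta^2$.

Consider the Markov chain that moves from $x$ to $x+b$ with probability
$$\nu_x(b)=\mu(b)F(x+b)/TF(x).$$
It is reversible, with stationary law $\pi=F\cdot TF/\langle F,TF\rangle$. A stationary step $(X_0,X_1)$ equals $(x,y)$ with probability $F(x)F(y)\mu(y-x)/\langle F,TF\rangle$.

We have $\|F\cdot TF/\lambda-F^2\|_1=\mathbb E_F\kappa\le\delta$. Together with the definitions, this gives
$$|\langle F,TF\rangle-\lambda|\le\delta\lambda,\qquad \|\pi-F^2\|_1\le2\delta,\qquad \|\nu_x-\lambda^{-1}\mu\theta_x\|_1=\kappa(x). \tag{2}$$

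**Lemma 3.2 (slow variation).** Put $\beta=\sqrt{\delta\log(1/(\lambda\delta))}$. Then
$$\mathbb E\,\Delta(X_0,X_1)\ll\beta,\qquad \mathbb E\,\|\nu_{X_0}-\nu_{X_1}\|_1\ll\beta .$$

*Proof.* Let $R=1/(\lambda\delta)$. Let $\bar\theta_x(a)$ be the point of $[1/R,R]$ nearest to $\theta_x(a)$, and put $\ell_x(a)=\log\bar\theta_x(a)$. Let $\int$ denote summation over $(x,a,b)$ with weight $F(x)F(x+b)\mu(a)\mu(b)$. This weight is invariant under $(x,b)\mapsto(x+b,-b)$. Therefore
$$\begin{aligned}
I&:=\int\big(\theta_x(a)-\theta_{x+b}(a)\big)\big(\ell_x(a)-\ell_{x+b}(a)\big)\\
&=2\sum_{x,a,b}\mu(a)\mu(b)\,\ell_x(a)\big[F(x+a)F(x+b)-F(x)F(x+a+b)\big]\\
&=2\sum_{x,a}\mu(a)\,\ell_x(a)\big[F(x+a)\,TF(x)-F(x)\,TF(x+a)\big].
\end{aligned}$$
The last bracket is unchanged if $TF$ is replaced by $u=TF-\lambda F$. Hence
$$I\le4(\log R)\langle TF,|u|\rangle\le8\lambda^2\beta^2 .$$

Truncation is monotone and 1-Lipschitz, so
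$$(\theta-\theta')(\log\bar\theta-\log\bar\theta')\ge(\bar\theta-\bar\theta')^2/(\bar\theta+\bar\theta').$$
Also, since $\bar\theta\le\theta+1/R$,
$$\int\big(\bar\theta_x(a)+\bar\theta_{x+b}(a)\big)\le2\|TF\|^2+2\langle F,TF\rangle/R\ll\lambda^2 .$$
Cauchy–Schwarz now gives $\int|\bar\theta_x(a)-\bar\theta_{x+b}(a)|\ll\lambda^2\beta$. Dividing by $\langle F,TF\rangle$, we get
$$\mathbb E\,|\bar\theta_{X_0}-\bar\theta_{X_1}|_\mu\ll\lambda\beta.$$

To remove the truncation, note that $|\theta-\bar\theta|\le(1+\theta^2)/R$, and that $\mathbb E_F\theta_x(a)^2=1$ for every $a$. So $\mathbb E_F|\theta_x-\bar\theta_x|_\mu\le2\lambda\delta$. By (2),
$$\mathbb E_\pi\min\big(1,\lambda^{-1}|\theta_x-\bar\theta_x|_\mu\big)\le4\delta .$$
Since $\delta\le\beta$, the first claim follows from the triangle inequality.

For the second claim, (2) gives $\|\nu_x-\nu_y\|_1\le2\Delta(x,y)+\kappa(x)+\kappa(y)$. Moreover, $\mathbb E_\pi\kappa\le\mathbb E_F[(1+\kappa)\kappa]/(1-\delta)\le2\delta$. ∎

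## 4. Generators in a space of small dimension

**Lemma 4.1.** Let $\mu$ be a symmetric probability measure supported on a subspace $\Gamma\le G$ of dimension at most $D$. Let $Q\ge C_0pD\log(e/\lambda)$ be an integer, and let $F$ be a $(\lambda,Q^{-150})$-eigenfunction for $\mu$. Then
$$\mathbb E_F\min_{K\le\Gamma}|\theta_x-1_K|_\mu\ll Q^{-20}\lambda .$$

*Proof.* Here $\delta=Q^{-150}$, so $\beta\ll Q^{-74}$. Put $\tau=Q^{-21}$ and $n=Q^{25}$.

*Choosing a subspace.* Fix $x$ and start with $K=\Gamma$. While $K$ has a hyperplane $K'$ with $\nu_x(K\setminus K')<\tau$, replace $K$ by $K'$. Call the final subspace $K_x$. Then
$$\nu_x(\Gamma\setminus K_x)\le D\tau. \tag{3}$$
Moreover, if a character $\chi$ of $\Gamma$ is nontrivial on $K_x$, then $\nu_x\{\chi\ne1\}\ge\tau$.

Let $\tilde\nu_x$ be the average of $\nu_x$ and the point mass at $0$. For such a $\chi$,
$$|\tilde\nu_x(\chi)|\le\sum_b\nu_x(b)\frac{|1+\chi(b)|}2\le1-\tau\big(1-\cos(\pi/p)\big)\le1-\tau/p^2 .$$
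Let $U_x$ be the uniform measure on $K_x$. Cauchy–Schwarz and Parseval on $\Gamma$ give
$$\|\tilde\nu_x^{*n}-\tilde\nu_x^{*n}*U_x\|_1\le p^{D/2}e^{-n\tau/p^2}\le e^{-Q}. \tag{4}$$

*Finding a coset on which $\theta$ is almost constant.* Let $Y_0,\dots,Y_n$ be the stationary lazy chain, whose step law at $y$ is $\tilde\nu_y$. By Lemma 3.2 and the triangle inequality, for $i\le n$,
$$\mathbb E\,\Delta(Y_0,Y_i)\ll n\beta,\qquad \mathbb E\,\|\tilde\nu_{Y_0}-\tilde\nu_{Y_i}\|_1\ll n\beta .$$
Couple this chain with the walk from $Y_0$ whose increments are independent with the fixed law $\tilde\nu_{Y_0}$, using an optimal coupling at each step. The probability that any pair of increments differs is $\ll n^2\beta$.

Let $W_x$ be the translate by $x$ of $\tilde\nu_x^{*n}*U_x$. The coupling and (4) give
$$\mathbb E_{x\sim\pi}\,\mathbb E_{y\sim W_x}\Delta(x,y)\ll n^2\beta+e^{-Q}\ll Q^{-24}.$$
The measure $W_x$ is a mixture of uniform measures on cosets of $K_x$. Choose a coset $C_x$ of $K_x$ that minimizes $a(x)=\mathbb E_{y\in C_x}\Delta(x,y)$. Since $a\le1$, (2) gives
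$$\mathbb E_F\,a(x)\ll Q^{-24}. \tag{5}$$

*Using torsion.* We claim that, for every $x$,
$$\min_{K\le\Gamma}|\theta_x-1_K|_\mu\le\lambda\big(2p\,a(x)+D\tau+\kappa(x)\big). \tag{6}$$
If $a(x)>1/(2p)$, take $K=\{0\}$. Since $\theta_x(0)=1$, the left side is at most $|\theta_x|_\mu\le\lambda(1+\kappa(x))$, which suffices.

Otherwise, the set $C'=\{y\in C_x:\Delta(x,y)<1\}$ has density at least $1-1/(2p)$ in $C_x$. Fix $b\in K_x$. At least half of the $y\in C_x$ satisfy $y+jb\in C'$ for all $0\le j<p$. For every $y$,
$$\prod_{j=0}^{p-1}\theta_{y+jb}(b)=1 .$$
So $1$ lies between the smallest and largest of these factors, and therefore
$$|\theta_x(b)-1|\le\sum_{j=0}^{p-1}|\theta_x(b)-\theta_{y+jb}(b)|.$$
Averaging over the $y$ just described gives
$$|\theta_x(b)-1|\le2p\,\mathbb E_{y\in C_x}1_{C'}(y)\,|\theta_x(b)-\theta_y(b)| .$$
For $y\in C'$ we have $|\theta_x-\theta_y|_\mu=\lambda\Delta(x,y)$. Hence the elements $b\in K_x$ contribute at most $2p\lambda a(x)$ to $|\theta_x-1_{K_x}|_\mu$. By (2) and (3), the remaining elements contribute at most $\lambda(D\tau+\kappa(x))$. This proves (6).

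The lemma follows by taking expectations in (6) and using (5). ∎

## 5. Sets that look like subspaces cannot drift

We return to a measure $\mu$ with a sampler. Define the **defect** of a set $B\subseteq G$ by
$$\operatorname{def}(B)=\mathbb E_\omega\min_{K\le\Gamma_\omega}\mu_\omega(B\,\triangle\,K).$$
Every subspace has defect zero. The point of the next lemma is that its bound does not depend on $N$.

**Lemma 5.1.** Let $s>0$ and $m\ge16(D+1)/s$. Let $S,B_0,\dots,B_N\subseteq G$ satisfy
$$\operatorname{def}(B_i)\le\frac{s}{8(D+2)}\quad(0\le i\le N),\qquad \mu\big((S\cap B_{i-1})\setminus B_i\big)\le s\quad(1\le i\le N).$$
Then $\mu\big((S\cap B_0)\setminus B_N\big)\le(2D+1)s$.

*Proof.* Put $i_0=0$ and $I_0=S\cap B_0$. Given $i_{j-1}$ and $I_{j-1}$, let $i_j$ be the first later index with $\mu(I_{j-1}\setminus B_{i_j})>s$, and put $I_j=I_{j-1}\cap B_{i_j}$. Stop if there is no such index.

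By the choice of $i_j$, and since $I_{j-1}\subseteq B_{i_{j-1}}$, we have $\mu(I_{j-1}\setminus B_{i_j-1})\le s$. Hence
$$s<\mu(I_{j-1}\setminus I_j)\le2s .$$
If the process stops at $I_J$ with $J\le D$, then $\mu(I_J\setminus B_N)\le s$, and the conclusion follows.

Suppose instead that $I_{D+1}$ is defined. For $0\le j\le D+1$, let $K_j\le\Gamma_\omega$ minimize $\mu_\omega(B_{i_j}\triangle K_j)$. By Markov's inequality, with probability at least $3/4$,
$$\sum_{j=0}^{D+1}\mu_\omega(B_{i_j}\triangle K_j)<s/2 .$$
By (1) and Chebyshev's inequality, with probability at least $1-4(D+1)/(ms)\ge3/4$,
$$\mu_\omega(I_{j-1}\setminus I_j)>s/2\qquad(1\le j\le D+1).$$

Fix an $\omega$ with both properties. Each set $I_{j-1}\setminus I_j$ contains a point outside all the symmetric differences. That point lies in $K_0\cap\dots\cap K_{j-1}$ but not in $K_j$. So the intersections $K_0\cap\dots\cap K_j$, for $0\le j\le D+1$, form a strictly decreasing chain of $D+2$ subspaces of $\Gamma_\omega$. This contradicts $\dim\Gamma_\omega\le D$. ∎

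## 6. Proof of Theorem 2.1

**Proposition 6.1.** Assume the hypotheses on $\mu,Q,m$ of Theorem 2.1. Let $F$ be a $(\lambda,Q^{-200})$-eigenfunction with $\lambda\ge\eta$. Then some subspace $H$ satisfies (a), (c) and
$$\max E_HF\ge\frac1{4\|F\|_1}.$$

*Proof.*

**Step 1: the ratios are close to sets of small defect.** Let $T_\omega$ be the averaging operator of $\mu_\omega$, and put $\delta_\omega=\|T_\omega F-\lambda F\|/\lambda$. Apply (1) to $h=F(x+\cdot)$ and sum over $x$. This gives $\mathbb E_\omega\|T_\omega F-TF\|^2\le1/m$, so $\mathbb E_\omega\delta_\omega\le2Q^{-200}$.

If $\delta_\omega\le Q^{-150}$, then Lemma 4.1 applies to $\mu_\omega$ and $F$. Otherwise, the choice $K=\{0\}$ gives
$$\mathbb E_F\min_{K\le\Gamma_\omega}|\theta_x-1_K|_{\mu_\omega}\le\langle F,T_\omega F\rangle\le\lambda(1+\delta_\omega)\le2\lambda Q^{150}\delta_\omega .$$
Consequently, the function
$$\xi(x)=\lambda^{-1}\,\mathbb E_\omega\min_{K\le\Gamma_\omega}|\theta_x-1_K|_{\mu_\omega}$$
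satisfies $\mathbb E_F\xi\ll Q^{-20}$.

Let $B_x=\{b:\theta_x(b)\ge1/2\}$. For every set $K$ we have $|\theta_x-1_{B_x}|\le|\theta_x-1_K|$ pointwise. Since $\mathbb E_\omega\mu_\omega=\mu$, it follows that
$$|\theta_x-1_{B_x}|_\mu\le\lambda\xi(x),\qquad \operatorname{def}(B_x)\le2\lambda\xi(x). \tag{7}$$

From now on, $\kappa$, $\Delta$ and the Markov chain refer to $\mu$. Call $x$ *good* if $\xi(x)+\kappa(x)\le Q^{-10}$. The remaining points have measure $\ll Q^{-10}$ under both $F^2$ and $\pi$. For good $x$, (7) gives
$$\mu(B_x)\ge(1-Q^{-10})\lambda. \tag{8}$$

**Step 2: making the set of generators constant.** Put $s=Q^{-8}\lambda$. Join two good points $x,y$ if $\mu(B_x\triangle B_y)\le s$. Let $\Omega_1,\Omega_2,\dots$ be the connected components of this graph. Choose $x_i\in\Omega_i$, and set $S_i=B_{x_i}$.

For $x\in\Omega_i$, apply Lemma 5.1 with $S=G$ along a path from $x_i$ to $x$. Its defect hypothesis holds by (7). We obtain
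$$\mu(S_i\setminus B_x)\le(2D+1)s\le Q^{-7}\lambda\qquad(x\in\Omega_i). \tag{9}$$

By (7), good points with $\Delta(x,y)\le Q^{-9}$ lie in the same component. Lemma 3.2 therefore shows that $X_0$ and $X_1$ lie in a common component with probability $1-O(Q^{-10})$. Put
$$F_i=F1_{\Omega_i},\qquad w_i=\|F_i\|^2,\qquad c_i=\sum_{x\in\Omega_i,\ y\notin\Omega_i}F(x)F(y)\mu(y-x).$$
Then $\sum_iw_i=1-O(Q^{-10})$ and $\sum_ic_i\ll Q^{-10}\lambda$.

Give component $i$ the weight $w_i$. The components with $c_i>Q^{-7}\lambda w_i$ have total weight $O(Q^{-3})$. Those with $\|F_i\|_1>2w_i\|F\|_1$ have total weight at most $1/2$. So we can fix $i$ with
$$c_i\le Q^{-7}\lambda w_i,\qquad \|F_i\|_1\le2w_i\|F\|_1. \tag{10}$$

Write $S=S_i$. By (7), (9) and (10),
$$\begin{aligned}
\sum_{b\in S}\mu(b)\sum_xF_i(x)F_i(x+b)
&\ge\sum_{x\in\Omega_i}F(x)^2\sum_{b\in S}\mu(b)\theta_x(b)-c_i\\
&\ge w_i\big(\mu(S)-3Q^{-7}\lambda\big).
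\end{aligned}$$
In terms of the unitary Fourier transform, this says that
$$\sum_\chi|\widehat F_i(\chi)|^2\sum_{b\in S}\mu(b)\big(1-\operatorname{Re}\chi(b)\big)\le3Q^{-7}\lambda w_i. \tag{11}$$

**Step 3: finding the subspace.** Put $s'=Q^{-2}\lambda$ and start with $H=G$. While $H$ has a hyperplane $H'$ with $\mu((S\cap H)\setminus H')\le s'$, replace $H$ by $H'$. The final subspace $H$ satisfies (c).

The subspaces visited have defect zero. So Lemma 5.1 gives
$$\mu(S\setminus H)\le(2D+1)s'\le\lambda/(2Q).$$
Together with (8), this proves (a).

If $\chi$ is nontrivial on $H$, the stopping rule shows that the inner sum in (11) is at least
$$s'\big(1-\cos(2\pi/p)\big)\ge Q^{-4}\lambda .$$
The operator $E_H$ is the orthogonal projection onto the characters that are trivial on $H$. Therefore
$$\langle F_i,E_HF_i\rangle\ge(1-3Q^{-3})w_i\ge w_i/2 .$$
Finally, (10) gives
$$\max E_HF\ge\max E_HF_i\ge\frac{w_i}{2\|F_i\|_1}\ge\frac1{4\|F\|_1}.\qquad∎$$

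*Proof of Theorem 2.1.* Take $g$ and $\lambda$ from Lemma 3.1 with $\delta=Q^{-200}$. For all small $c>0$, the function $(g+c)/\|g+c\|$ is a $(\lambda,\delta)$-eigenfunction. Apply Proposition 6.1, and let $c\to0$ along a sequence on which $H$ is constant. This gives a subspace $H$ satisfying (a), (c) and $\max E_Hg\ge\|g\|^2/(4\|g\|_1)$.

Since $g$ is a convex combination of translates of $f$, we have $\|g\|_1=\|f\|_1$ and $\max E_Hf\ge\max E_Hg$. Hence
$$\max E_Hf\ge\frac{\eta^{2M}}{16}\cdot\frac{\|f\|^2}{\|f\|_1}\ge\exp(-Q^{402})\frac{\|f\|^2}{\|f\|_1}.\qquad∎$$

## 7. Polynomial maps and tensors

*Proof of Theorem A.* We sample along a random affine subspace, as is standard in low-degree testing. Choose independent uniform $y_0,\dots,y_t\in\mathbb F_p^n$, and put
$$b_z=\Phi(y_0+z_1y_1+\dots+z_ty_t),\qquad z\in\{0,1\}^t .$$
These vectors are pairwise independent, each with law $\mu$. As a function of $z$, the vector $b_z$ is a polynomial of degree at most $d$, so it has at most $(t+1)^d$ coefficients in $G$. Every $b_z$ lies in the span of those coefficients. Thus we have a $(2^t,(t+1)^d)$-sampler.

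Let $R=pd\varepsilon^{-1}\log(e/\eta)\ge2$. Take
$$t=\lceil C_1R^2\rceil,\qquad D=(t+1)^d,\qquad Q=\lceil C_0RD\rceil .$$
Then $\log(Q^{400}\eta^{-2})\ll R\log(t+1)\ll R\sqrt t$. So $2^t\ge Q^{400}\eta^{-2}$ if the absolute constant $C_1$ is large enough. Since $1/\varepsilon\le Q\le R^{O(d)}$, Theorem D gives the result. ∎

The *bias* of a multilinear form $\Lambda$ is the mean of $e^{2\pi i\Lambda/p}$. For forms of order $d\ge2$, the partition rank $\operatorname{PR}$ satisfies
$$\log_p\frac1{\operatorname{bias}\Lambda}\ \le\ \operatorname{PR}(\Lambda)\ \le\ C_d\log_p\frac1{\operatorname{bias}\Lambda}. \tag{12}$$
The first inequality is [L, Theorem 1.7], and the second is [CY, Theorem 1.1].

**Lemma 7.1.** In the tensor graph, every subspace $H$ contains a $k$-simple subspace with $k\le C_{d+1}\log_p(1/\mu(H))$.

*Proof.* The form $(v_1,\dots,v_d,w)\mapsto w(v_1\otimes\dots\otimes v_d)$ on $V_1\times\dots\times V_d\times H^\perp$ has bias $\mu(H)$. By (12), it equals
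$$\sum_{j=1}^k\alpha_j(v_{I_j})\,\beta_j(v_{[d]\setminus I_j},w),$$
where $k$ obeys the stated bound and $\emptyset\ne I_j\subseteq[d]$. Regard $\alpha_j$ as a linear form on $V_{I_j}$, and put $H_I=\bigcap_{j:I_j=I}\ker\alpha_j$. Every $w\in H^\perp$ vanishes on $\bigcap_IH_I\otimes V_{[d]\setminus I}$, so this subspace lies in $H$. ∎

*Proof of Theorem B.* Apply Theorem A with $\varepsilon=1/2$, and then Lemma 7.1. The resulting coset of $H$ is a disjoint union of $k$-simple sets. By averaging, the closed set has density at least $\rho$ in one of them. ∎

The preprint [CY] is needed only to make $k$ linear in $\log(2/\eta)$. The conjecture itself follows from Theorem A and the subspace case [GJ, Corollary 1.12]. For fixed $p$ and $d$, the published bounds [J, M] give $k$ polynomial in $\log(2/\eta)$.

**Optimality of $k$.** Let $d\ge2$ and $A=U\otimes V_2\otimes\dots\otimes V_d$, where $\operatorname{codim}U=r$. This set is $p^{-r}$-closed. If $k<r$, every $k$-simple subspace contains $v\otimes L$ for some $v\notin U$ and some $2k$-simple subspace $L\le V_2\otimes\dots\otimes V_d$. So $A$ has density at most $1/|L|$ in each of its cosets. This tends to zero as the dimensions of the $V_i$ grow.

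We next answer [GJ, Question 1.9] for the tensor graph. Gowers and Janzer showed that the answer is negative for general Cayley graphs.

**Corollary 7.2.** For every $d$ and $0<\eta,\varepsilon<1$ there are $c>0$ and $l\in\mathbb N$ with the following property. Let $p=2$, and let $B$ be the set of nonzero rank-one tensors of order $d$. Let $A$ be $\eta$-closed for the uniform measure on $B$. Then there are $B'\subseteq B$ with $|B'|\ge c|B|$, and a nonempty set $Z$, such that

- $Z$ is $(1-\varepsilon)$-closed for the uniform measure on $B'$;
- from each point of $Z$, a walk of $2l$ uniform steps from $B$ ends in $A$ with probability at least $c$.

*Proof.* Assume that $V_1$ is the largest factor, and suppose first that $|V_1|-1\ge4/\eta$. The measure $\mu$ is a mixture of the point mass at $0$ and the uniform measure on $B$. The latter has weight $a\ge2^{-d}$, so $A$ is $(1-a+a\eta)$-closed for $\mu$.

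Apply Theorem 2.1 with the sampler above and with $Q\ge2^{d+1}/\eta$. We obtain a subspace $H$, a coset $Z_0$ of $H$, and constants $\rho,s>0$ depending only on $d$ and $\eta$, with the following properties. The set $A$ has density at least $\rho$ in $Z_0$. The set $B'=B\cap H$ has size at least $\eta|B|/2$. By (c), each nontrivial character of $H$ has mean at most $1-s$ on $B'$.

These means are also at least $-1/2$. Indeed, fix nonzero $v_2,\dots,v_d$. The sum of a character over the subspace $\{v_1:v_1\otimes\dots\otimes v_d\in H\}$ is nonnegative, and removing $v_1=0$ subtracts $1$. So the mean on $B'$ is at least $-2/(\eta(|V_1|-1))$.

By Parseval and Chebyshev, there is therefore $l=l(d,\eta,\varepsilon)$ with the following property. From all but an $\varepsilon/2$ fraction of the points of $Z_0$, a walk of $2l$ steps from $B'$ ends in $A$ with probability at least $\rho/2$. Let $Z$ be the set of these points. It is $(1-\varepsilon)$-closed for $B'$. A walk with steps from $B$ uses only steps from $B'$ with probability at least $(\eta/2)^{2l}$, which gives the second property.

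If $|V_1|-1<4/\eta$, then $|B|$ is bounded in terms of $d$ and $\eta$. Choose $x,x+b\in A$ with $b\in B$, and take $Z=\{x,x+b\}$ and $B'=\{b\}$. The walk returns to its starting point with probability at least $|B|^{-l}$. ∎

## 8. Global hypercontractivity

We work in the tensor graph with $d\ge2$. Let $\Pi_r$ be the orthogonal projection onto the functions of degree at most $r$. Norms still use counting measure.

**Proposition 8.1 (level inequality).** For $0<\gamma<1$ there is $C=C(p,d,\gamma)\ge1$ with the following property. Let $r\ge1$ be an integer, and suppose that $A$ has density at most $\alpha$ in every $Cr$-restriction. Then every $h$ with $|h|\le1_A$ satisfies
$$\|\Pi_rh\|^2\le\exp(Cr^C)\,\alpha^{1-\gamma}|A| .$$

*Proof.* We may assume that $\Pi_rh\ne0$. Put
$$w=\|\Pi_rh\|^2/|A|,\qquad a_j=\|T^j1_A\|/\|1_A\|,\qquad \eta=p^{-r/\gamma}.$$
The eigenvalue of $T$ at a character is the bias of the corresponding form. Since $T^j1_A\ge|T^jh|$, the first inequality in (12) gives
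$$a_j\ge\sqrt w\,p^{-rj}=\sqrt w\,\eta^{\gamma j}.$$
As $\gamma<1$, there is a least $j$ with $a_{j+1}\ge\eta a_j$. For this $j$ we have $a_j\le\eta^j$. Hence $a_j\ge\sqrt w\,a_j^\gamma$, that is,
$$w\le(a_j^2)^{1-\gamma}. \tag{13}$$

Apply Theorem 2.1 to $f=T^j1_A$, using the sampler and parameters from the proof of Theorem A with $\varepsilon=1/2$. Here $\|f\|^2/\|f\|_1=a_j^2$. So there is $H$ with $\mu(H)\ge\eta/2$ and
$$\max E_H1_A\ge\max E_Hf\ge\exp(-C'r^{C'})\,a_j^2,$$
where $C'=C'(p,d,\gamma)$.

By Lemma 7.1, $A$ has at least this density in a $k$-simple set with $k=O_{d,\gamma}(r)$. Dropping the constraint $H_{[d]}$ turns that set into a $k$-restriction, and loses a factor of at most $p^k$ in density. Thus $a_j^2\le\exp(Cr^C)\alpha$ for a suitable $C$. Now apply (13). ∎

*Proof of Theorem C.* Put $N=\lceil q\rceil+1$ and $\gamma=1/(2N)$, and let $C_*$ be the constant of Proposition 8.1. Define
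$$k_0=0,\qquad r_i=r+2^dk_i,\qquad k_{i+1}=\lceil C_*r_i\rceil,\qquad K=\max_{i<N}\exp(C_*r_i^{C_*}).$$
The $k_i$ increase, and $k_N\le Cr$ for a suitable $C=C(p,d,q)$. By scaling, we may assume that $\sigma=1$.

Fix $t\ge1$, and let $\alpha_i$ be the largest density of $\{|g|>t\}$ in a $k_i$-restriction. Let $\mathcal R$ be a $k_i$-restriction with $i<N$. The Fourier support of $1_{\mathcal R}$ lies in
$$\sum_{\emptyset\ne I\subsetneq[d]}H_I^\perp\otimes V_{[d]\setminus I}^* .$$
So $1_{\mathcal R}$ has degree at most $2^dk_i$, and $g1_{\mathcal R}$ has degree at most $r_i$.

Let $A=\mathcal R\cap\{|g|>t\}$. Let $h=g/|g|$ on $A$ and $h=0$ elsewhere. By Proposition 8.1,
$$t^2|A|^2\le|\langle g1_{\mathcal R},h\rangle|^2\le\|g1_{\mathcal R}\|^2\,\|\Pi_{r_i}h\|^2\le\|g1_{\mathcal R}\|^2\,K\alpha_{i+1}^{1-\gamma}|A| .$$
Hence
$$\frac{|A|}{|\mathcal R|}\le Kt^{-2}\,\alpha_{i+1}^{1-\gamma}\ \mathbb E_{x\in\mathcal R}|g(x)|^2 .$$

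For $1\le i<N$, this gives $\alpha_i\le Kt^{-2}\alpha_{i+1}^{1-\gamma}$. For $i=0$, the only restriction is $G$, and we keep the factor $\mathbb E|g|^2$. Since $\alpha_N\le1$ and $(1-\gamma)^i\ge1/2$ for $i<N$, iteration gives
$$\Pr[|g|>t]\le(Kt^{-2})^{\sum_{i<N}(1-\gamma)^i}\,\mathbb E|g|^2\le K^Nt^{-q-1}\,\mathbb E|g|^2 .$$
Therefore
$$\mathbb E|g|^q\le\mathbb E|g|^2+\int_1^\infty qt^{q-1}\Pr[|g|>t]\,dt\le(1+qK^N)\,\mathbb E|g|^2 .$$
After increasing $C$, we have $1+qK^N\le\exp(Cr^C)$. ∎
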